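# Volume polynomials depend on the characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the basis generating polynomial of a finite projective plane is not a limit of volume polynomials of complex projective varieties. Consequently the set of volume polynomials depends on the ground field, already for cubics in seven variables. This answers a question of Grund, Huh, Michałek, Süss and Wang. We also show that the Bergman class of a finite projective plane is not a limit of multiples of classes of irreducible complex surfaces. The proof uses multigraded Cayley–Chow forms to turn small intersection numbers into constraints on filtrations of a coordinate ring. Over ℂ, these constraints contradict the spectral gap of the incidence graph.

## 1. Introduction

Varieties are irreducible, and $k$ is an algebraically closed field. Following [GHMSW], a *realizable volume polynomial over $k$* is a polynomial
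$$\frac{\lambda}{d!}\int_Y(x_1D_1+\dots+x_nD_n)^d,$$
where $\lambda\in\mathbb Q_{\ge0}$ and the $D_i$ are semiample divisors on a $d$-dimensional projective variety $Y$ over $k$. A *volume polynomial over $k$* is a limit of such polynomials. The set of these limits is denoted $\mathbb V^d_n(\mathbb R,k)$. It encodes all continuous homogeneous inequalities among intersection numbers of nef divisors over $k$. See [H3] for a survey.

### The problem and previous results

Grund, Huh, Michałek, Süss and Wang [GHMSW, §§1, 5] state two open questions:

- Does $\mathbb V^d_n(\mathbb R,k)$ depend on $k$?
- Is the basis generating polynomial of the Fano plane a volume polynomial in characteristic other than 2?

The following was known.

1. The set does not depend on $k$ when $n=2$ (Huh [H1]) or $d=2$ (Huang–Huh–Michałek–Wang–Wang [HHMWW]). In both cases it consists of all Lorentzian polynomials.
2. The supports of *realizable* volume polynomials are exactly the algebraic polymatroids, and the Fano polynomial is *realizable* exactly in characteristic 2 [GHMSW]. This rests on exact algebraic dependence, as do the recent results on duality of Larson–Le [LL] and Grund [G]. It does not control limits, where the degrees are unbounded and there need be no algebraic dependence.
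3. Volume polynomials are Lorentzian [BH], and they satisfy the reverse Khovanskii–Teissier inequalities and the correlation inequalities of Huh–Michałek–Wang–Xiao [HMWX]. These hold over every field. Zeng's inequalities [Z] concern degree at least four and hold in every algebra with the Kähler package. None of these inequalities excludes the Fano cubic.

### Results

Let $\Pi$ be a finite projective plane of order $q\ge2$, not necessarily Desarguesian. Let $E$ be its set of $q^2+q+1$ points. A *basis* is a non-collinear triple. The letter $B$ denotes a basis and $\ell$ denotes a line. Put
$$g_\Pi=\sum_B\prod_{i\in B}x_i .$$

**Theorem A.** In characteristic zero, no volume polynomial has the same support as $g_\Pi$. In particular, the Fano polynomial is not a volume polynomial over $\mathbb C$.

**Corollary B.** If $k$ has characteristic $p>0$, then
$$\mathbb V^d_n(\mathbb R,k)\not\subseteq\mathbb V^d_n(\mathbb R,\mathbb C)\qquad\text{for all } d\ge3,\ n\ge p^2+p+1 .$$

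By item 1, the bound $d\ge 3$ is optimal.

The main step is an inequality that is uniform in the degree. Let $(z_i)_{i\in E}$ be rational functions on a complex projective threefold $X$, generating a field of transcendence degree 3. For $A\subseteq E$, let $d_A$ be the number of solutions of three general affine-linear equations in the $z_i$, $i\in A$. Solutions are counted on a dense open set where all the $z_i$ are regular. Write $d=d_E$, so that $0\le d_A\le d$.

**Theorem C.** There is $\varepsilon=\varepsilon(\Pi)>0$ such that, for all such $X$ and $(z_i)$,
$$\sum_B(d-d_B)+\sum_\ell d_\ell\ \ge\ \varepsilon d .$$

For $\Pi=PG(2,p)$ in characteristic $p$, the corresponding linear forms on $\mathbb A^3$ make the left side zero.

Huh [H2] raised the question whether the Bergman class of every matroid can be approximated by multiples of classes of irreducible subvarieties. Theorem C gives a negative answer over $\mathbb C$.

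**Corollary D.** In the complex permutohedral variety, the Bergman class of $\Pi$ is not a limit of positive multiples of classes of irreducible surfaces.

We do not decide whether two different positive characteristics give different sets. In particular, the Fano question remains open in odd characteristic.

### Method

Osserman and Trager [OT] replace a multiprojective variety by the hypersurface of products of linear spaces that meet it. Its multidegrees then become partial degrees of a single polynomial. In §3 we apply this to a family joining a threefold to one of its projections. This bounds the weights of certain filtrations of the coordinate ring, with constants independent of the degree.

In §4, Hermitian inner products turn the filtrations into vectors that violate the spectral gap of $\Pi$. This step draws on the convexity argument of Kempf and Ness [KN] and on Izeki and Nayatani's comparison of buildings with Hilbert space [IN]. A related use of scaling appears in quantitative Sylvester–Gallai theorems [BDWY].

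In §§5–6 we deduce Theorem A from Theorem C.

## 2. Conventions

Until §7 we work over $\mathbb C$ and put $n=|E|$. For $\mathbb Q$-divisors, $N\le N'$ means that $N'-N$ is effective. We freely pull divisors back to smooth birational models. We use three standard facts on smooth projective threefolds.

**Monotonicity.** If $N\le N'$ and $M,M'$ are nef, then $NMM'\le N'MM'$.

**Hodge index.** If $M$ is nef, the form $(N,N')\mapsto MNN'$ has at most one positive eigenvalue.

**Maxima.** Let $N_1,\dots,N_r$ be semiample $\mathbb Q$-divisors, and choose $c$ with all $cN_j$ base point free. Pass to a model on which the fractional ideal $\sum_j\mathcal O(cN_j)$ is invertible. Locally it then equals one of its summands. Hence the coefficientwise maximum $N=\max_jN_j$ is semiample, its formation commutes with further pullback, and the effective divisors $N-N_j$ have no common point.

In the setting of Theorem C, we similarly pass to a model on which $1$ and the $z_i$, $i\in A$, generate an invertible sheaf $\mathcal O(H_A)$ for every $A$. The divisor $H_A$ is base point free and is the maximum of the polar divisors of these functions. Put $H=H_E$. Then $H_A\le H$ and $d_A=H_A^3$. If $d_B>0$, then $d_B=[\mathbb C(X):\mathbb C(z_i:i\in B)]$.

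## 3. A bound from multigraded Cayley–Chow forms

We use the following case of the results of [OT] (Proposition 3.1 and Corollaries 4.2 and 5.10).

**Theorem 3.1 (Osserman–Trager).** Let $Y\subseteq\mathbb P^{n_1}\times\mathbb P^{n_2}$ be a variety, with projections $p_i$ and hyperplane classes $\xi_i$. Suppose that
$$0\le\beta_i\le n_i,\qquad \beta_1+\beta_2=\dim Y+1,\qquad \dim p_i(Y)\ge\beta_i-1.$$
Then the pairs of linear spaces of codimensions $\beta_1,\beta_2$ whose product meets $Y$ form an irreducible hypersurface. It is defined by a bihomogeneous form $F$ in Plücker coordinates. Some positive power of $F$ has degree $\int_Y\xi_1^{\beta_1}\xi_2^{\beta_2-1}$ in the second set of variables.

Let $X$ and $z_i$ be as in Theorem C. Replacing $\mathbb C(X)$ by the subfield generated by the $z_i$ divides every $d_A$ by the same integer. So in §§3–4 we assume that the $z_i$ generate $\mathbb C(X)$.

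Put $z_0=1$ and $\hat A=A\cup\{0\}$. The vector $z=(z_i)_{i\in\hat E}$ maps $X$ birationally onto a threefold $\bar X\subseteq\mathbb P^n$ of degree $d$. Let $C(u)$ be its ordinary Cayley–Chow form. This is an irreducible polynomial of total degree $4d$ in a $4\times(n+1)$ matrix $u$. It vanishes exactly when the four rows of $u$, viewed as linear forms, have a common zero on $\bar X$. Let $e_A$ be its degree in the variables of the columns indexed by $\hat A$.

**Lemma 3.2.** $e_A\le H^3+H^2H_A+HH_A^2+H_A^3$.

*Proof.* Let
$$Y\subseteq\mathbb P(\mathbb C^{\hat E}\oplus\mathbb C^{\hat A})\times\mathbb P^1$$
be the closure of the set of points $([sz:tz_{\hat A}],[s:t])$. This fourfold is birational to the bundle of lines in $\mathcal O(-H)\oplus\mathcal O(-H_A)$, compatibly with the maps to the first factor. The projective bundle formula gives
$$\int_Y\xi_1^4=H^3+H^2H_A+HH_A^2+H_A^3.$$

For $st\ne0$, the fibre of $Y$ over $[s:t]$ is a linearly embedded copy of $\bar X$. Thus Theorem 3.1 applies with $\beta=(4,1)$. It gives a form $F$ whose degree in $(s,t)$ is at most $\int_Y\xi_1^4$.

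Write four linear forms on the first factor as a matrix $(u,v)$, and regard $F$ as a polynomial in $u,v,s,t$. Extend $v$ by zero outside the columns $\hat A$. For $st\neq0$, the four forms have a common zero on the fibre exactly when $C(su+tv)=0$.

The polynomial $C(u+tv)$ is irreducible, because $u\mapsto u+tv$ is an automorphism of $\mathbb C[u,v,t]$. Its degree in $t$ is $e_A$. Its homogenization
$$C'=s^{\,e_A-4d}\,C(su+tv)$$
is therefore irreducible of degree $e_A$ in $(s,t)$, and it is divisible by neither $s$ nor $t$. The form $F$ vanishes on a dense subset of $\{C'=0\}$. Hence $C'$ divides $F$, which proves the bound. ∎

Let $R$ be the homogeneous coordinate ring of $\bar X$. Let $F_A^t\subseteq R_m$ be the span of the monomials of degree $m$ that have degree at least $t$ in the variables indexed by $\hat A$. Mumford's comparison of Chow and Hilbert weights [M, Proposition 2.11] gives
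$$\sum_{t=1}^m\dim F_A^t=e_A\frac{m^4}{24}+O(m^3).$$
Since $\dim R_m=dm^3/6+O(m^2)$, we obtain
$$\lim_{m\to\infty}\frac{\sum_{t=1}^m\dim F_A^t}{m\dim R_m}\ \le\ \frac{H^3+H^2H_A+HH_A^2+H_A^3}{4d}.\tag{1}$$

## 4. Proof of Theorem C

### 4.1. Choosing an inner product

Let $W$ be a nonzero finite-dimensional complex vector space, and put $\tau=\operatorname{tr}/\dim W$. For a Hermitian inner product $h$, write $\pi_h(V)$ for the orthogonal projection onto a subspace $V$. On $h$-self-adjoint operators we use the Euclidean inner product
$$\langle U,U'\rangle=20\,\tau(UU').$$
The factor 20 only simplifies later constants.

**Lemma 4.1.** Let each of $U_1(h),\dots,U_r(h)$ have the form $cI+\sum_jc_j\pi_h(V_j)$, with fixed subspaces $V_j$ and fixed constants $c\in\mathbb R$, $c_j\ge0$. Suppose that for each $i$ there is $h_i$ with $\|U_i(h_i)\|\le\rho$. Then for every $\eta>0$ there is $h$ with
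$$\Big\|\frac1r\sum_iU_i(h)\Big\|\le\rho+\eta .$$

*Proof.* The Hermitian inner products on $W$ form a complete Riemannian symmetric space. The tangent space at $h$ consists of the $h$-self-adjoint operators $U$, with the norm above. The geodesics through $h$ are $s\mapsto h(e^{sU}\cdot,\cdot)$.

For a subspace $V$ with basis $v_1,\dots,v_a$, the function
$$\varphi_V(h)=\frac{20}{\dim W}\log\|v_1\wedge\dots\wedge v_a\|_h^2$$
has gradient $\pi_h(V)$. Along a geodesic it is a positive multiple of the logarithm of a positive combination of exponentials, so it is convex. The function $\varphi_W$ is affine along geodesics.

Hence each $U_i$ is the gradient of a geodesically convex function $\varphi_i$, and
$$\varphi_i(h)\ge\varphi_i(h_i)-\rho\operatorname{dist}(h,h_i).$$
The average $\varphi$ of the $\varphi_i$ is thus bounded below by a constant minus $\rho\operatorname{dist}(h,h_1)$. So $\varphi+(\rho+\eta)\operatorname{dist}(\cdot,h_1)$ attains a minimum. The distance function is 1-Lipschitz, so $\|\nabla\varphi\|\le\rho+\eta$ at that point. ∎

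### 4.2. Operators attached to flats

Suppose that Theorem C fails. Then there is a sequence of examples with
$$d_B/d\to1\ \text{ for all }B,\qquad d_\ell/d\to0\ \text{ for all }\ell.\tag{2}$$
For each example take $W=R_m$, with $m$ sufficiently large in terms of that example. Below, $o(1)$ tends to zero along the sequence, uniformly in $h$.

A *flat* $A$ is the empty set, a point or a line, with rank $r(A)=0,1,2$ respectively. Define
$$T_A(h)=\frac1m\sum_{t=1}^m\pi_h(F_A^t),\qquad U_A(h)=T_A(h)-\frac{r(A)+1}{4}I .$$
We have $0\le T_A(h)\le I$. The subspaces $F_A^t$ are nested, so the eigenvalues of $T_A(h)$ and their multiplicities do not depend on $h$.

Note that $H_\emptyset=0$, that $H_A^2=0$ when $A$ is a point, and that $H_\ell^3=o(d)$. Thus (1) and monotonicity give
$$\tau(T_A)\le\frac{r(A)+1}{4}+o(1).\tag{3}$$

Call a flat $A$ *adapted* to $B$ if $|A\cap B|=r(A)$.

**Lemma 4.2.** For each basis $B$ there is an inner product $h_B$ on $W$ with the following property. Let $A,A'$ be adapted to $B$, and put $S=\hat A\cap\hat B$ and $S'=\hat A'\cap\hat B$. Then for every $h$,
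$$\langle U_A(h),U_{A'}(h)\rangle\ \ge\ |S\cap S'|-\frac{|S||S'|}4-o(1).$$
Equality holds up to $o(1)$ if $A=A'$ or if $h=h_B$.

*Proof.* The field $\mathbb C(X)$ has a basis over $\mathbb C(z_i:i\in B)$ consisting of $d_B$ polynomials in the $z_i$. Homogenize them to elements $g_1,\dots,g_{d_B}$ of a common degree $m_0$. Consider the products $g_jz^\alpha$, where $z^\alpha$ is a monomial of degree $m-m_0$ in the four homogeneous variables indexed by $\hat B$. They are linearly independent in $W$.

Extend these products to a basis of $W$. Give $g_jz^\alpha$ the weight $y=\alpha/m\in\mathbb R^{\hat B}$, and give each added vector the weight $y=0$.

As $m\to\infty$, the products make up a fraction tending to $d_B/d$ of this basis. By (2) and the choice of $m$, the distribution of $y$ over the basis tends to the uniform distribution on the simplex $\{y\ge0,\ \sum y_i=1\}$. On that simplex, the means of $y_i$, $y_i^2$ and $y_iy_j$ ($i\ne j$) are $1/4$, $1/10$ and $1/20$.

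Write $y(S)=\sum_{i\in S}y_i$, and let $\mathbb E$ denote the average over the basis. Then
$$\mathbb E\,y(S)=\frac{|S|}4+o(1),\qquad \mathbb E\,y(S)y(S')=\frac{|S||S'|+|S\cap S'|}{20}+o(1).\tag{4}$$

A basis vector with $m\,y(S)\ge t$ lies in $F_A^t$. So $\tau(T_A)\ge\mathbb E\,y(S)$. Since $|S|=r(A)+1$, the bound (3) gives
$$\tau(T_A)=|S|/4+o(1).\tag{5}$$

For any subspaces $V,V'$ we have $\operatorname{tr}(\pi_h(V)\pi_h(V'))\ge\dim(V\cap V')$. Therefore
$$\tau(T_AT_{A'})\ge\frac{\sum_{t,t'}\dim(F_A^t\cap F_{A'}^{t'})}{m^2\dim W}\ge\mathbb E\,y(S)y(S').$$
Together with (4) and (5), this proves the inequality.

Let $h_B$ make our basis orthonormal, and let $Y_S$ be the diagonal operator with entries $y(S)$. The inclusions just used give $0\le T_A(h_B)-Y_S\le I$. Hence
$$\tau\big((T_A(h_B)-Y_S)^2\big)\le\tau\big(T_A(h_B)-Y_S\big)=o(1).$$
Equality at $h_B$ now follows from (4). Equality for $A=A'$ follows because $\|U_A(h)\|$ does not depend on $h$. ∎

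### 4.3. The contradiction

For $i\notin\ell$, choose $B$ consisting of $i$ and two points of $\ell$. Lemma 4.2 gives
$$\|U_i(h_B)+U_\ell(h_B)\|^2=1+\tfrac34+2\left(1-\tfrac64\right)+o(1)=\tfrac34+o(1).$$
Apply Lemma 4.1 to the operators $U_i+U_\ell$ for all non-incident pairs. Every point and every line occurs in $q^2$ such pairs. We obtain an inner product $h$ with
$$\Big\|\frac1n\Big(\sum_iU_i(h)+\sum_\ell U_\ell(h)\Big)\Big\|^2\le\frac34+o(1).$$

Pass to a subsequence along which the Gram matrix of the $2n+1$ vectors $U_i(h)$, $U_\ell(h)$, $U_\emptyset(h)$ converges. The limit is the Gram matrix of vectors $a_i,b_\ell,c$ in a Euclidean space. By Lemma 4.2,
$$\|a_i\|^2=1,\qquad\|b_\ell\|^2=\|c\|^2=\tfrac34,\qquad\langle a_i,c\rangle\ge\tfrac12,\qquad\langle b_\ell,c\rangle\ge\tfrac14,$$
and $\langle a_i,b_\ell\rangle\ge\frac12$ whenever $i\in\ell$.

The vector $w=\frac1n(\sum a_i+\sum b_\ell)$ satisfies $\|w\|\le\|c\|$ and $\langle w,c\rangle\ge\|c\|^2$. Hence $w=c$, and $\langle a_i,c\rangle=\frac12$ and $\langle b_\ell,c\rangle=\frac14$ for all $i,\ell$.

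Put $a_i'=a_i-\frac23c$ and $b_\ell'=b_\ell-\frac13c$. Then
$$\sum_ia_i'+\sum_\ell b_\ell'=0,\qquad\|a_i'\|^2=\|b_\ell'\|^2=\tfrac23,\qquad\langle a_i',b_\ell'\rangle\ge\tfrac13\quad(i\in\ell).$$

The incidence matrix $M$ of $\Pi$ satisfies $MM^{\mathsf T}=qI+J$, where $J$ is the all-ones matrix. So the bipartite incidence graph has the simple eigenvalues $\pm(q+1)$, and its other eigenvalues are $\pm\sqrt q$. On functions with sum zero, its largest eigenvalue is $\sqrt q$. Applying this to each coordinate of our vectors gives
$$\frac{2n(q+1)}3\le2\sum_{i\in\ell}\langle a_i',b_\ell'\rangle\le\sqrt q\,\Big(\sum_i\|a_i'\|^2+\sum_\ell\|b_\ell'\|^2\Big)=\frac{4n\sqrt q}3,$$
where the first sum runs over incident pairs. Thus $q+1\le2\sqrt q$, which is false for $q\ge2$. This proves Theorem C. ∎

## 5. Normalizing the coefficients

The next lemma is a Lorentzian version of the rigidity of finite projective spaces proved by Dress and Wenzel [DW].

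**Lemma 5.1.** Let $f=\sum_Bc_B\prod_{i\in B}x_i$ be a volume polynomial with all $c_B>0$. Then $f$ is obtained from $g_\Pi$ by positive rescaling of the variables.

*Proof.* Write $c_{aij}$ for the coefficient of $x_ax_ix_j$. For each point $a$, the matrix $(c_{aij})_{i,j}$ has at most one positive eigenvalue, by the Hodge index theorem.

If $a,i,j$ are distinct and collinear, this form vanishes on the plane spanned by the $i$th and $j$th coordinate vectors. A totally isotropic plane must meet the radical nontrivially. So columns $i$ and $j$ are proportional:
$$c_{aib}/c_{ajb}\ \text{ does not depend on the point $b$ off the line through }a,i,j.\tag{6}$$

For distinct collinear $i,j,k$, put $r(i,j;k)=c_{ikb}/c_{jkb}$, with $b$ off their line. Consider the quotient
$$\frac{r(i,j;k)}{r(i,j;k')}=\frac{c_{ikb}\,c_{jk'b}}{c_{jkb}\,c_{ik'b}}.$$
By (6), it is unchanged when one of $i,j,k,k'$ is moved along its line to $b$, avoiding $b$ itself. It is therefore invariant under perspectivities.

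It follows that a projectivity $\sigma$ of the line that fixes $i$ and $j$ satisfies $r(i,j;\sigma k)=\gamma\, r(i,j;k)$ for a constant $\gamma>0$. Taking the product over $k$ gives $\gamma=1$. In every projective plane, the projectivities of a line act 3-transitively on it. Hence $r(i,j;k)=r_{ij}$ does not depend on $k$.

Suppose $\{i,a,b\}$ and $\{j,a,b\}$ are distinct bases. The lines $ab$ and $ij$ meet at a point $k\ne i,j$, and we may assume $a\ne k$. By (6),
$$c_{iab}/c_{jab}=c_{iak}/c_{jak}=r_{ij}.\tag{7}$$

We have $r_{ij}r_{jk}r_{ki}=1$ for all distinct $i,j,k$. For collinear points this follows from the definition. For non-collinear points, apply (7) to one of the $(q-1)^2$ lines that miss all three.

Thus $r_{ij}=t_i/t_j$ for some $t_i>0$. By (7) and basis exchange, $c_B/\prod_{i\in B}t_i$ is constant. The constant can be absorbed into the $t_i$. ∎

## 6. Proof of Theorem A

A variety with finitely many semiample divisors in characteristic zero descends to a countable algebraically closed field, which embeds in $\mathbb C$. So it suffices to work over $\mathbb C$. Volume polynomials are preserved by positive rescaling of the variables. By Lemma 5.1, it therefore suffices to show that $g_\Pi$ is not a volume polynomial.

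Suppose that it is. After resolving singularities and perturbing, we have a sequence of smooth projective threefolds $X$, ample $\mathbb Q$-divisors $(D_i)_{i\in E}$ and constants $\lambda>0$ such that
$$[D_iD_jD_k]\longrightarrow\begin{cases}1&\text{if }\{i,j,k\}\text{ is a basis},\\0&\text{otherwise.}\end{cases}\tag{8}$$
Here brackets denote $\lambda$ times the intersection number, and repeated indices are allowed. We write $\approx$ and $\lesssim$ for equality and inequality up to $o(1)$.

We will construct functions that violate Theorem C. Their polar divisors must overlap so much that $\lambda d\approx 1$.

### 6.1. Effective divisors attached to lines

The following estimate is in the spirit of Bol's treatment of equality in Minkowski's quadratic inequality by inner parallel bodies.

**Lemma 6.1.** Let $M,N$ be ample $\mathbb Q$-divisors on a smooth projective threefold. Let $t>0$ be rational, with $tMN^2<M^2N$. Then
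$$\operatorname{vol}(M-tN)\ge M^3-3\int_0^t\frac{(M^2N-sMN^2)^2}{M^2N}\,ds .$$

*Proof.* By homogeneity we may assume that $M$ and $N$ are very ample. Choose a smooth irreducible surface $S\in|N|$, and a smooth irreducible curve $\Gamma\subset S$ cut out by a member of $|M|$.

For $0\le j<tm$, put
$$\delta=M^2N,\qquad \mu_j=(mM-jN)\cdot\Gamma=mM^2N-jMN^2.$$
Subtract $\Gamma$ repeatedly from $(mM-jN)|_S$. A line bundle of degree $e\ge0$ on $\Gamma$ has at most $e+1$ independent sections. A line bundle on $S$ of negative degree on the ample curve $\Gamma$ has none. Hence, uniformly in $j$,
$$h^0(S,mM-jN)\le\sum_{0\le r\le\mu_j/\delta}(\mu_j-r\delta+1)=\frac{\mu_j^2}{2\delta}+O(m).$$
For $tm$ an integer, subtracting $S$ repeatedly gives
$$h^0(mM-tmN)\ge h^0(mM)-\sum_{0\le j<tm}h^0(S,mM-jN).$$
Divide by $m^3/6$ and let $m\to\infty$. ∎

For each line put
$$M_\ell=\frac1{q^2-q}\sum_{i\notin\ell}D_i,\qquad N_\ell=\frac1q\sum_{i\in\ell}D_i .$$
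The numbers of ordered bases of types (off, off, off), (off, off, on) and (off, on, on) relative to $\ell$ are
$$q^2(q^2-1)(q^2-q),\qquad q^3(q^2-1),\qquad q^3(q+1).$$
So (8) gives
$$[M_\ell^3]\approx[M_\ell^2N_\ell]\approx[M_\ell N_\ell^2]\approx\kappa:=\frac{q+1}{q-1}.$$

For each fixed rational $t\in(0,1)$, Lemma 6.1 yields
$$\lambda\operatorname{vol}(M_\ell-tN_\ell)\ge\kappa(1-t)^3-o(1).$$
We can therefore let $t\to1$ slowly enough along the sequence that all the $M_\ell-tN_\ell$ are big. Choose effective $\mathbb Q$-divisors
$$Z_\ell\sim_{\mathbb Q}\frac{q-1}q(M_\ell-tN_\ell),\qquad\text{and put}\qquad P_i=\sum_{\ell\not\ni i}Z_\ell .$$

We have $\frac{q-1}q(M_\ell-N_\ell)=q^{-2}\sum_{j\in E}D_j-N_\ell$. There are $q^2$ lines missing $i$, and each $j\neq i$ lies on $q$ of them. Consequently
$$P_i\sim_{\mathbb Q}D_i+(1-t)\frac{q-1}q\sum_{\ell\not\ni i}N_\ell .$$
Thus the $P_i$ are ample and also satisfy (8). Multiply all the $Z_\ell$ by a common integer and adjust $\lambda$, so that the $P_i$ are very ample.

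Put $Z=\sum_\ell Z_\ell$. We have the following equalities of actual divisors:
$$L:=\sum_{i\in E}P_i=q^2Z,\qquad L_\ell:=\sum_{i\in\ell}P_i=q(Z-Z_\ell).\tag{9}$$
By (8), $[L^3]$ is bounded, $[P_i^2L]\approx0$ and $[L_\ell^3]\approx0$. Every nef divisor used below lies between $0$ and a fixed multiple of $L$. So all their normalized intersection numbers are bounded, and those containing a factor $P_i^2$ are $o(1)$.

### 6.2. The maximum of the $P_i$

Pass to a model on which all the maxima below are defined as in §2. Put $K=\max_{i\in E}P_i$.

**Lemma 6.2.** $[K^2P_i]\approx1$ for every $i$.

*Proof.* The lower bound follows from monotonicity and (8).

For the upper bound, fix $i$. For each line $\ell$ through $i$, put
$$Q_\ell=\frac1q\sum_{j\in\ell\setminus\{i\}}P_j=Z-Z_\ell-\frac1qP_i,\qquad\text{and let}\qquad G=\max_{\ell\ni i}Q_\ell .$$
Given $j\ne i$, choose a line $\ell$ through $i$ that misses $j$. Then
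$$G\le Z-P_i/q=Q_\ell+Z_\ell\le Q_\ell+P_j.$$
Hence
$$[G^2P_j]\lesssim[Q_\ell^2P_j]\approx\frac{q-1}q .$$
Since $P_i\le Z$, equation (9) gives $(q^2-1)P_i\le\sum_{j\ne i}P_j$. Therefore
$$(q^2-1)[G^2P_i]\lesssim(q^2+q)\frac{q-1}q=q^2-1 .$$

Finally, if $\ell$ is the line through $i$ and $j$, then $P_j\le Z-Z_\ell=Q_\ell+P_i/q$. So $K\le G+P_i$, and $[K^2P_i]\lesssim[G^2P_i]\lesssim1$. ∎

**Lemma 6.3.** $[K^3]\approx1$.

*Proof.* Fix a basis $B=\{1,2,3\}$ and put $K_B=\max(P_1,P_2,P_3)$.

*Step 1: $[K_B^3]\approx1$.* The three effective divisors $K_B-P_i$, $i\in B$, have no common point, so their product is zero. Expanding it gives
$$[K_B^3]=\sum_{i\in B}[K_B^2P_i]-\sum_{i<j\text{ in }B}[K_BP_iP_j]+[P_1P_2P_3].$$
Each bracket on the right lies between $[P_1P_2P_3]$ and some $[K^2P_i]$. By Lemma 6.2, $[K_B^3]\approx3-3+1=1$.

*Step 2: a third point on a line changes the maximum negligibly.* Let $i,j,k$ be distinct points of a line $\ell$. Put
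$$N=\max(P_i,P_j),\qquad N'=\max(P_i,P_j,P_k),\qquad\Delta_{ij;k}=N'-N\ge0 .$$
We claim that
$$[MM'\Delta_{ij;k}]\approx0\qquad\text{for }M,M'\in\{K,K_B\}.\tag{10}$$

Choose $a\in B\setminus\ell$. By (9), $P_a\le M\le Z\le P_a+L_\ell$. Also $N'\le K$ and $N'\le L_\ell$. Thus
$$1\approx[P_aP_iP_j]\le[MN^2]\le[MNN']\le[MN'^2]\le[P_aK^2]+[L_\ell^3]\approx1 .$$
Consider the Gram matrix of $N,\Delta_{ij;k},M'$ for the form $[M\,\cdot\,\cdot\,]$. It is bounded, and by the last display every subsequential limit has the shape
$$\begin{pmatrix}1&0&u\\0&0&v\\u&v&w\end{pmatrix}.$$
Its determinant is $-v^2$. If $v\neq0$, it has two positive eigenvalues, contrary to the Hodge index theorem. This proves (10).

*Step 3: $[K^3]\approx[K_B^3]$.* Let $a\notin B$, and let $b$ be the point where the line through $3$ and $a$ meets the line through $1$ and $2$. Set $\Delta_{ij;k}=0$ when $k\in\{i,j\}$. Then
$$P_a\le\max(P_3,P_b)+\Delta_{3b;a}\le K_B+\Delta_{12;b}+\Delta_{3b;a}.$$
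So the effective divisor $K-K_B$ is bounded above by a sum of at most $2n$ divisors $\Delta_{ij;k}$. By (10),
$$[K^3]-[K_B^3]=[(K-K_B)(K^2+KK_B+K_B^2)]\approx0 .\qquad∎$$

### 6.3. Conclusion

On the original threefold, choose general functions
$$z_i\in H^0(X,\mathcal O(P_i))\subset\mathbb C(X).$$
On every model, the polar divisor of $z_i$ is at most $P_i$. Hence $H\le K$ and $H_\ell\le L_\ell$, so
$$\lambda d\le[K^3]\approx1,\qquad\lambda d_\ell\le[L_\ell^3]\approx0 .$$

Let $B=\{i,j,k\}$ be a basis. By Bertini's theorem, the zero divisors of $z_i,z_j,z_k$ meet transversally in $P_iP_jP_k$ points, all outside the support of $L$. The map $(z_i,z_j,z_k)$ is therefore dominant, of degree at least $P_iP_jP_k$. So
$$1\approx[P_iP_jP_k]\le\lambda d_B\le\lambda d\lesssim 1.$$

Thus $d_B/d\to1$ for every basis and $d_\ell/d\to0$ for every line. This contradicts Theorem C and proves Theorem A. ∎

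## 7. Proofs of the corollaries

Partial derivatives preserve volume polynomials [GHMSW, Corollary 1.4], and so does setting a variable to zero. On matroid supports these operations are contraction and deletion. So Theorem A also excludes, in characteristic zero, every matroid that has a finite projective plane as a minor.

**Proof of Corollary B.** Let $\Pi=PG(2,p)$, and represent its points by linear forms on $k^3$. These define a map $\mathbb A^3\to(\mathbb P^1)^E$. Let $Y$ be the closure of the image, and let $D_i$ be the pullback of $\mathcal O(1)$ from the $i$th factor.

We have $D_i^2=0$. The projection of $Y$ to three factors is birational if they form a basis, and is not dominant otherwise. So the volume polynomial of the $D_i$ is $g_\Pi$. By Theorem A, it is not a volume polynomial over $\mathbb C$.

For $d>3$, write $g_\Pi=\sum_\alpha c_\alpha x^\alpha/\alpha!$ and put $\nu=(d-3,0,\dots,0)$. By the cone construction of [GHMSW, §2], the polynomial
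$$f=\sum_\alpha c_\alpha\frac{x^{\alpha+\nu}}{(\alpha+\nu)!}$$
is realizable over $k$. Since $\partial_1^{d-3}f=g_\Pi$, it is not a volume polynomial over $\mathbb C$. To add variables, add zero divisors. ∎

The phenomenon is not confined to polynomials with vanishing coefficients. Since $\mathbb V^3_{|E|}(\mathbb R,\mathbb C)$ is closed, the ample divisors $D_i+\delta\sum_jD_j$ on $Y$ also give examples for all small rational $\delta>0$.

**Proof of Corollary D.** Let $\mathcal X$ be the complex permutohedral variety, with torus $(\mathbb C^*)^E/\mathbb C^*$. For nonempty $A\subseteq E$, let $h_A$ be the pullback of the hyperplane class under $\mathcal X\to\mathbb P(\mathbb C^A)$.

Let $\Delta_\Pi\in H_4(\mathcal X,\mathbb Z)$ be the Bergman class. By the dragon Hall–Rado formula [BES], the number $h_Ah_{A'}\cdot\Delta_\Pi$ equals $1$ if $A$ and $A'$ have rank at least 2 and $A\cup A'$ has rank 3. Otherwise it equals $0$. With $\varepsilon$ as in Theorem C, put
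$$\theta=\sum_B(h_E^2-h_B^2)+\sum_\ell h_\ell^2-\varepsilon h_E^2 .$$
Then $\theta\cdot\Delta_\Pi=-\varepsilon$, and $h_{\{i,j\}}h_E\cdot\Delta_\Pi=1$ for all $i\neq j$.

Let $S\subset\mathcal X$ be an irreducible surface. If $S$ meets the torus, consider the coordinate functions on the affine cone over its image in $\mathbb P(\mathbb C^E)$. Three general affine-linear equations amount to two homogeneous equations and a normalization, so $d_A=h_A^2\cdot S$. Theorem C then gives $\theta\cdot S\ge0$.

If $S$ lies in a boundary divisor, then some map $\mathcal X\to\mathbb P(\mathbb C^{\{i,j\}})$ is constant on $S$. In that case $h_{\{i,j\}}h_E\cdot S=0$.

So all positive multiples of classes of irreducible surfaces lie in the union of one closed half-space and finitely many hyperplanes. This closed set does not contain $\Delta_\Pi$. ∎
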